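\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\OO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\tors}{\operatorname{tors}}
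\newcommand{\et}{\text{\'et}}

\begin{document}

\title{Holomorphic Forms and Torsion Zero-Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Roitman's torsion theorem fails over function fields for every smooth projective variety in characteristic zero which carries a non-zero holomorphic form of degree $m\geq2$. For each prime $p$, the Albanese kernel acquires infinitely many copies of $\Q_p/\Z_p$ over an extension of transcendence degree $m-1$. It follows that a surface satisfies Roitman's theorem up to bounded torsion over all extension fields if and only if $p_g=0$.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic zero. For a field extension $K/k$, the Albanese kernel is the group
\[
T(X_K):=\ker\left(\CH_0(X_K)_{\deg 0}\longrightarrow \Alb_X(K)\right).
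\]
Two classical results describe it when $K$ is algebraically closed. By Mumford \cite{mumford} and Roitman \cite{roitman72}, it is infinite-dimensional if $K$ is uncountable and $H^0(X,\Omega^m_X)\neq0$ for some $m\geq2$. By Roitman's torsion theorem \cite{roitman80, bloch}, it is always torsion free. For arbitrary $K$, the latter theorem and a norm argument give
\begin{align}\label{eq:kernel}
T(X_K)_{\tors}=\ker\left(\CH_0(X_K)\longrightarrow\CH_0(X_{\overline K})\right),
\end{align}
and this group measures the failure of Roitman's theorem over $K$.

The group \eqref{eq:kernel} has mostly been studied for varieties without holomorphic forms of higher degree. Colliot-Th\'el\`ene and Raskind \cite{CTR} control it by means of $\mathcal K_2$-cohomology for surfaces with $p_g=0$. If $T(X_\Omega)=0$ for a universal domain $\Omega$, then a single integer kills all the groups $T(X_K)$ (see \cite[App. A]{kahn-albanese}). For surfaces with $\CH_0(X_\Omega)=\Z$, Kahn \cite{kahn-torsion} proved that the least such integer is the exponent of $\NS(X)_{\tors}$. Beyond this range, there are a number of examples. Asakura and Saito \cite{asakura-saito} found infinite torsion on certain generic surfaces over $p$-adic fields. Alexandrou and Schreieder \cite{alexandrou-schreieder} constructed varieties over non-closed fields with torsion zero-cycles that escape even Bloch's map. In these results the variety is chosen to suit the argument, and they give no information about a variety fixed in advance, such as a given quintic threefold.

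One is led to ask for which $X$ Roitman's theorem survives all extensions of the ground field, at least up to bounded torsion. Mumford's theorem suggests that holomorphic forms should be the obstruction. His argument cannot decide this, since the invariant he attaches to a zero-cycle lies in a $\Q$-vector space. Our main result shows that every form of degree at least two is indeed an obstruction, at every prime.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic zero, with $H^0(X,\Omega^m_X)\neq0$ for some $m\geq2$. Let $p$ be a prime and let $Z\subset X$ be a closed subset of dimension less than $m$. Then there are an extension $K/k$ of transcendence degree $m-1$ and a subgroup
\[
\bigoplus_{\N}\Q_p/\Z_p\subset T(X_K)
\]
whose image in $\CH_0((X\setminus Z)_K)$ has infinite corank.
\end{theorem}

No genericity or good reduction assumption is made, and $k=\overline\Q$ is allowed. The field $K$ is not finitely generated over $k$, but it follows that every finite abelian group embeds in \eqref{eq:kernel} for a finitely generated $K/k$ (see Cor. \ref{cor:finite-groups}). For surfaces, the question above is answered completely.

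\begin{theorem}\label{thm:surfaces}
Let $X$ be a smooth projective surface over an algebraically closed field $k$ of characteristic zero. There is an integer $N\geq1$ which kills $T(X_K)_{\tors}$ for all $K/k$ if and only if $p_g(X)=0$.
\end{theorem}

The ``if'' direction is a standard consequence of the Merkurjev--Suslin theorem, in the spirit of \cite{CTR}. In dimension at least three we prove only one implication. The other one, that the torsion is bounded when there are no forms of degree $\geq2$, would follow from the generalised Bloch conjecture and is not proved here.

The proof replaces the target $\Omega^m_K$ of Mumford's invariant by the differential forms of a $p$-adic valuation ring of $K$, which have torsion. By Fontaine \cite{fontaine}, the order of $\dlog\zeta$ is unbounded as $\zeta$ runs through the $p$-power roots of unity. He used this to detect torsion points of abelian varieties by $1$-forms, and our invariant extends his construction to forms of higher degree. The torsion cycles come from curves in $X$ which are $p$-adically close to a nodal curve. Their Jacobians contain $\mu_{p^\infty}$, and the invariant of $\zeta$ is computed by a residue at the node. Differential forms in mixed characteristic were used earlier to detect cycles modulo $p$ by Bloch--Esnault \cite{bloch-esnault} and Totaro \cite{totaro}.

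\subsection{Notations}
A variety is an integral separated scheme of finite type over a field. The corank of a $p$-primary group is the number of copies of $\Q_p/\Z_p$ in its maximal divisible subgroup. All discrete valuation rings have characteristic zero, hence are excellent, and have residue characteristic $p$. Once such a ring $\OO$ is fixed, $\Omega^j_Y$ means $\Omega^j_{Y/\OO}$ for any $\OO$-scheme $Y$. For a line bundle $\cL$ on $Y$, we write $c_1(\cL)\in H^1(Y,\Omega^1_Y)$ for its image under $\dlog$.

\section{An Integral Version of Mumford's Invariant}
Throughout this section, $\OO\subset V$ is a local inclusion of discrete valuation rings with fraction fields $E\subset K$, and $m$ is an integer such that $\Omega^{m+1}_V=0$. We put $M:=\Omega^m_V$. Tensor products with $M$ are taken over $V$.

\subsection{Traces of differential forms}\label{sub:traces}
We need a version of the classical trace of differential forms for complete intersections (cf. \cite[\S16]{kunz}). Since $M$ will be a torsion module, we give the construction in full.

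Call a $V$-scheme $Y$ \emph{admissible} of relative dimension $r\in\{0,1\}$ if it is a flat projective local complete intersection of pure relative dimension $r$, with smooth generic fibre. Embed $Y$ in a product $P$ of projective spaces over $V$, of relative dimension $n$. The ideal $I$ of $Y$ is locally generated by a regular sequence $f_1,\dots,f_{n-r}$. We abbreviate
\[
df:=df_1\wedge\dots\wedge df_{n-r},\qquad f^\vee:=(f_1\wedge\dots\wedge f_{n-r})^\vee\in\det(I/I^2)^{-1}.
\]
The dualising sheaf is $\omega_{Y/V}=\Omega^n_{P/V}|_Y\otimes\det(I/I^2)^{-1}$. We identify its restriction to $Y_K$ with $\Omega^r_{Y_K/K}$ by
\begin{align}\label{eq:generic}
\tau\longmapsto(\tilde\tau\wedge df)\otimes f^\vee,
\end{align}
where a tilde denotes a local lift to $P$. Duality provides a trace $\Tr_Y\colon H^r(Y,\omega_{Y/V})\to V$, which extends the usual trace on the generic fibre and commutes with base change (see \cite[Thm. 3.6.5]{conrad}).

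Locally, $\Omega^1_P$ is the direct sum of $\Omega^1_V\otimes\OO_P$ and $\Omega^1_{P/V}$. Since $\Omega_V^{m+1}=0$, the wedge product gives
\[
\Omega_P^{m+n}=M\otimes\Omega^n_{P/V},\qquad\Omega_P^{m+n+1}=0.
\]
We define
\begin{align}\label{def:gamma}
\gamma_Y\colon\Omega^{m+r}_Y\longrightarrow M\otimes\omega_{Y/V},\qquad\eta\longmapsto(\tilde\eta\wedge df)\otimes f^\vee.
\end{align}

\begin{lemma}\label{lemma:gamma}
The map \eqref{def:gamma} is well-defined and independent of the embedding.
\end{lemma}
\begin{proof}
The kernel of $\Omega^\ast_P\to\Omega^\ast_Y$ is generated by the $f_i$ and the $df_i$, so the choice of $\tilde\eta$ is irrelevant. A change of generators of $I$ multiplies $df$, modulo $I$, by a determinant and $f^\vee$ by its inverse.

To compare embeddings in $P$ and $P'$, it suffices to compare $P$ with $P\times P'$. Let $u_j$ be affine coordinates on $P'$ and let $a_j$ be local functions on $P$ with $a_j|_Y=u_j|_Y$. Then $Y\subset P\times P'$ is locally defined by the $f_i$ and the $u_j-a_j$. As $\Omega_P^{m+n+1}=0$, we have
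\[
\tilde\eta\wedge df\wedge\bigwedge_jd(u_j-a_j)=\tilde\eta\wedge df\wedge\bigwedge_jdu_j .
\]
The same formula holds for the relative form $\tilde\tau$ in \eqref{eq:generic}. Hence the two embeddings define the same sheaf $\omega_{Y/V}$ of rational forms and the same map $\gamma_Y$.
\end{proof}

The functor $H^r(Y,-)$ is right exact on quasi-coherent sheaves. We may therefore define the $V$-linear map
\[
\int_Y\colon H^r(Y,\Omega_Y^{m+r})\xrightarrow{\ \gamma_Y\ }H^r(Y,M\otimes\omega_{Y/V})=M\otimes H^r(Y,\omega_{Y/V})\xrightarrow{\ \Tr_Y\ }M.
\]

\begin{lemma}\label{lemma:divisors}
Let $Y$ be admissible of relative dimension one, let $\eta\in H^0(Y,\Omega^m_Y)$ and let $Y'\subset Y$ be an effective Cartier divisor.
\begin{enumerate}[label=$(\roman*)$]
\item\label{horizontal} If $Y'$ is flat over $V$ with reduced generic fibre, then
\[
\int_{Y'}\eta|_{Y'}=\varepsilon\int_Y\eta\wedge c_1(\OO_Y(Y')),
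\]
where the sign $\varepsilon$ depends only on conventions.
\item\label{vertical} If $p=0$ on $Y'$, then $p\cdot c_1(\OO_Y(Y'))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose local equations $\lambda_a$ for $Y'$ on an open cover. Up to a sign fixed by convention, $c_1(\OO_Y(Y'))$ is the class of the cocycle $\dlog(\lambda_a/\lambda_b)$.

In \ref{horizontal}, flatness of $Y'$ shows that the residue sequence
\[
0\longrightarrow M\otimes\omega_{Y/V}\longrightarrow M\otimes\omega_{Y/V}(Y')\longrightarrow M\otimes\omega_{Y'/V}\longrightarrow0
\]
is exact. Compute $\gamma_{Y'}$ with the equations $\tilde\lambda_a,f_1,\dots,f_{n-1}$. We find that $\gamma_Y(\eta\wedge d\lambda_a)/\lambda_a$ is a local lift of $\gamma_{Y'}(\eta|_{Y'})$. Two such lifts differ by $\gamma_Y(\eta\wedge\dlog(\lambda_a/\lambda_b))$. It remains to see that the composite
\[
H^0(Y',\omega_{Y'/V})\longrightarrow H^1(Y,\omega_{Y/V})\xrightarrow{\ \Tr_Y\ }V
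\]
is $\Tr_{Y'}$ up to a universal sign. As $V$ is torsion free, this can be checked on the generic fibre, where it is the description of the trace by residues.

For \ref{vertical}, write $p=\lambda_a\mu_a$. Then $p\dlog(\lambda_a/\lambda_b)=\mu_ad\lambda_a-\mu_bd\lambda_b$ is a coboundary.
\end{proof}

\subsection{The invariant of a zero-cycle}\label{sub:invariant}
Let $\cX$ be a projective $\OO$-scheme with generic fibre $X$ and let $\theta\in H^0(\cX,\Omega^m_{\cX})$. We do not assume that $\cX$ is regular.

Let $L/K$ be a finite extension and let $V_L$ be the integral closure of $V$ in $L$. The scheme $\Spec V_L$ is regular and finite over $V$, hence admissible. A point $x\in X(L)$ extends uniquely to $\bar x\colon\Spec V_L\to\cX$, and we put
\[
\Phi_V(L,x):=p\int_{\Spec V_L}\bar x^\ast\theta\in M.
\]

\begin{proposition}\label{prop:invariant}
There is a homomorphism $\Phi_V\colon\CH_0(X_K)\to M$ such that
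\[
\Phi_V(x_\ast[\Spec L])=\Phi_V(L,x)
\]
for every finite extension $L/K$ and every $x\in X(L)$.
\end{proposition}
\begin{proof}
Let $W$ be a smooth projective integral curve over $K$, let $g\colon W\to X_K$ be a morphism and let $\phi\in K(W)^\ast$. We claim that
\begin{align}\label{eq:reciprocity}
\sum_{y\in W}v_y(\phi)\,\Phi_V(K(y),g\circ y)=0.
\end{align}
By resolution of singularities and embedded resolution of curves on excellent surfaces (see \cite{lipman} and \cite[\S9.2]{liu}), $W$ has a regular flat projective model $\mathcal W$ over $V$ with the following properties: $g$ extends to a morphism $\mathcal W\to\cX$, and the closure $\bar y$ of each zero or pole $y$ of $\phi$ is regular. Then $\mathcal W$ is admissible and $\bar y=\Spec V_{K(y)}$. The divisor of $\phi$ on $\mathcal W$ is $\sum v_y(\phi)\bar y+\sum n_jF_j$, where the $F_j$ are reduced components of the special fibre. Its first Chern class vanishes, and so \eqref{eq:reciprocity} follows from Lemma \ref{lemma:divisors} applied to $\eta=g^\ast\theta$.

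Next let $L'/L/K$ be finite extensions and let $x\in X(L)$. Apply \eqref{eq:reciprocity} to the constant map $\mathbb P^1_L\to X_K$ given by $x$, and to the minimal polynomial of a primitive element of $L'/L$. This yields $\Phi_V(L',x)=[L':L]\,\Phi_V(L,x)$.

Hence the formula in the statement defines a homomorphism on the group of zero-cycles. By \eqref{eq:reciprocity}, it factors through rational equivalence.
\end{proof}

\begin{lemma}\label{lemma:support}
Let $Z\subset X$ be closed of dimension less than $m$. There is an integer $b\geq0$, independent of $V$, such that $p^b\Phi_V$ vanishes on the image of $\CH_0(Z_K)$.
\end{lemma}
\begin{proof}
By Hironaka's theorem and induction on the dimension, there is a smooth projective $E$-scheme $Z'$ of dimension less than $m$, with a morphism $Z'\to Z$ along which every field-valued point lifts. Choose a projective model $\mathcal Z'$ of $Z'$ over $\OO$ which maps to $\cX$. The pull-back of $\theta$ to $\mathcal Z'$ vanishes on the generic fibre, so it is killed by some $p^b$. For $x\in Z(L)$, the map $\bar x$ factors through $\mathcal Z'$, whence $p^b\bar x^\ast\theta=0$.
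\end{proof}

\section{Constructing the torsion cycles}
In this section, $X$, $Z$, $m$ and $p$ are as in Theorem \ref{thm:main}, and $\theta$ is a non-zero holomorphic $m$-form on $X$. We write $t=(t_1,\dots,t_{m-1})$ and $dt=dt_1\wedge\dots\wedge dt_{m-1}$, and similarly for a second set of variables $s$.

\subsection{A family of curves with a node}

\begin{lemma}\label{lemma:family}
There are an affine open neighbourhood $B\subset\Spec k[t]$ of the origin, a family of stable curves $D\to B$ with smooth total space and smooth generic fibre, and a morphism $g\colon D\to X$, such that:
\begin{enumerate}[label=$(\roman*)$]
\item The fibre $D_0$ is irreducible with exactly one node $q$, and its normalisation has genus at least two.
\item\label{sigma} The section $\sigma_B\in H^0(D,\omega_{D/B})$ defined by $g^\ast\theta=dt\wedge\sigma_B$ does not vanish at $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
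Choose a point $q\in X$ and an $m$-dimensional subspace of $T_qX$ on which $\theta$ is non-zero. By Bertini's theorem, this subspace is the tangent space of a smooth connected complete intersection $Y\subset X$ of dimension $m$. Choose homogeneous polynomials $F_2,\dots,F_{m-1}$ which cut out a smooth connected surface $S\subset Y$ through $q$.

Let $H$ be the hyperplane class and let $e$ be the exceptional curve of the blow-up of $S$ at $q$. For $d\gg0$, the class $dH-2e$ is very ample. A general member is smooth and connected of genus at least two, and meets $e$ transversally. Its image in $S$ is an irreducible curve, cut out by a polynomial $F_1$, whose only singularity is a node at $q$.

Pick a linear form $G$ with $G(q)\neq0$ and set
\[
D:=\{F_i=t_iG^{\deg F_i},\ 1\leq i\leq m-1\}\subset Y\times\Spec k[t].
\]
The projection $D\to Y$ is an isomorphism near $(q,0)$. The projection to $\Spec k[t]$ is flat along $D_0$ and smooth along $D_0\setminus\{q\}$. Thus, over a small neighbourhood $B$ of the origin, $D$ is smooth and is a family of stable curves. Its generic fibre is smooth because the characteristic is zero. Finally, \ref{sigma} holds as $g^\ast\theta$ generates $\Omega^m_{D/k}=dt\wedge\omega_{D/B}$ at $q$.
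\end{proof}

\subsection{The field $K$}\label{sub:field}
Let $E_0\subset k$ be a finitely generated field over which $X$, $Z$, $\theta$, the data of Lemma \ref{lemma:family} and the two branches at $q$ are defined. Let $k_0$ be the algebraic closure of $E_0$ in $k$ and fix an embedding $k_0\subset\overline\Q_p$. Then $E_0$ lies in a finite extension $F$ of $\Q_p$. We put
\[
E:=k_0\cap F,\qquad\OO:=k_0\cap\OO_F.
\]
Thus $\OO$ is a henselian discrete valuation ring with completion $\OO_F$, and $\overline E=k_0$. Let $\varpi$ be a uniformiser and let $\kappa$ be the residue field. From now on we regard all our data as defined over $E$.

After enlarging $F$, the normalisation of $D_0$, marked by the two points above $q$, has a stable model over $\OO$. Gluing the two marked sections gives a stable model $\cD_0$ of $D_0$ (see \cite{DM, knudsen}). We also fix a flat projective model $\cX$ of $X$ over $\OO$. After multiplying $\theta$ by a power of $p$, we extend it to $\theta\in H^0(\cX,\Omega^m_{\cX})$.

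Let $R$ be the henselisation of $\OO[s]$ at the maximal ideal $(\varpi,s)$, and let $\widehat R$ be its $p$-adic completion. The ring $\widehat R$ has no $p$-torsion and maps to $\OO_F[[s]]$. Put
\[
V_0:=R_{(\varpi)},\qquad K_0:=\Frac R.
\]
For a finite extension $E'/E$ inside $k_0$, with valuation ring $\OO'$, we put
\[
V':=V_0\otimes_{\OO}\OO',\qquad K':=K_0\otimes_EE'.
\]
The residue field of $V_0$ is contained in $\Frac\kappa[[s]]$, so it is a regular extension of $\kappa$. Hence $V'$ is a discrete valuation ring with fraction field $K'$, and its residue field is infinite since $m\geq2$. The union of the fields $K'$ is
\begin{align}\label{def:K}
K_\infty:=K_0\otimes_Ek_0,
\end{align}
which has transcendence degree $m-1$ over $k_0$.

The module $\Omega^1_{V_0}$ is free on the $ds_i$, and $\Omega^1_{\OO'}$ is cyclic. Therefore
\begin{align}\label{eq:forms}
\Omega^{m+1}_{V'}=0,\qquad\Omega^m_{V'}=ds\wedge\left(V'\otimes_{\OO'}\Omega^1_{\OO'}\right),\qquad\Omega^m_{\OO'}=0.
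\end{align}
In particular, Proposition \ref{prop:invariant} gives $\Phi_{V'}\colon\CH_0(X_{K'})\to\Omega^m_{V'}$. If $\zeta\in E'$ is a $p^r$-th root of unity, then $\dlog\zeta$ is killed by $p^r$. Thus $u\,ds\wedge\dlog\zeta\in\Omega^m_{V'}$ makes sense for every $u\in\widehat R$.

\begin{lemma}\label{lemma:fontaine}
Let $u\in\widehat R$ be non-zero. There is $\zeta\in\mu_{p^\infty}(k_0)$ such that $u\,ds\wedge\dlog\zeta\neq0$ in $\Omega^m_{V'}$ for every $E'$ containing $\zeta$.
\end{lemma}
\begin{proof}
We use Fontaine's theorem \cite[Th\'eor\`eme 1]{fontaine} in the following form. There is a constant $c_F$ such that, for $\zeta$ of order $p^r$, every element of $\overline\Z_p$ which kills $\dlog\zeta\in\Omega^1_{\overline\Z_p/\OO_F}$ has $p$-adic valuation at least $r-c_F$.

Write $u=\varpi^au'$ with $u'\notin\varpi\widehat R$. Then $u'$ is a unit in $V_0/p^r$ for all $r$. If $r$ is large, then $\varpi^a\dlog\zeta$ is non-zero in $\Omega^1_{\overline\Z_p/\OO_F}$, hence in $\Omega^1_{\OO'}$ for every $E'\ni\zeta$. We conclude by \eqref{eq:forms}, as $V'$ is faithfully flat over $\OO'$.
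\end{proof}

\subsection{Roots of unity in the Jacobian}
Fix an integer $j\geq1$. For $N\geq0$, consider the substitution
\begin{align}\label{eq:substitution}
t_1=p^Ns_1^j,\qquad t_i=p^Ns_i\quad(2\leq i\leq m-1).
\end{align}

\begin{lemma}\label{lemma:model}
For $N\gg0$, the substitution \eqref{eq:substitution} defines a morphism $\Spec R[1/p]\to B$, and the pull-back of $D$ extends to a stable curve $\cD$ over $R$ whose restriction to $R/(s)=\OO$ is $\cD_0$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the quasi-projective $\OO$-scheme of tricanonically embedded stable curves of the relevant genus (see \cite[\S1]{DM}). A basis of $H^0(\cD_0,\omega_{\cD_0/\OO}^{\otimes3})$ defines an $\OO$-point of $\mathcal H$, which lies in an affine open subset $\Spec A$. Lifting this basis to sections of $\omega_{D/B}^{\otimes3}$ near $D_0$, we get an $\OO$-algebra homomorphism $A\to E[t]_{(t)}$ whose value at $t=0$ is the given $\OO$-point.

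Each of finitely many generators of $A$ maps to a fraction $P/Q$ with $P,Q\in E[t]$, $P(0)\in\OO$ and $Q(0)=1$. For $N\gg0$, the substitution \eqref{eq:substitution} turns $P$ and $Q$ into elements of $\OO[s]$, and $Q$ becomes a unit of $R$. The same applies to an equation for the complement of $B$, normalised to have constant term $1$. We obtain a map $A\to R$, and we let $\cD$ be the pull-back of the universal curve.
\end{proof}

Choose a section $\sigma\in H^0(\cD,\omega_{\cD/R})$ which over $R[1/p]$ is a power of $p$ times the pull-back of $\sigma_B$. Let $\nu\colon\widetilde\cD_0\to\cD_0$ be the gluing map, and write $q\colon\Spec\OO\to\cD_0$ also for the section of nodes. Taking the difference of the values on the two branches gives an exact sequence of \'etale sheaves
\begin{align}\label{eq:node}
0\longrightarrow\Z/p^r\longrightarrow\nu_\ast\Z/p^r\longrightarrow q_\ast\Z/p^r\longrightarrow0.
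\end{align}
The boundary of $1$ is a class in $H^1_{\et}(\cD_0,\Z/p^r)$. The rings $R$ and $\OO$ are henselian with the same residue field. By proper base change, this class extends uniquely to
\[
\chi_r\in H^1_{\et}(\cD,\Z/p^r).
\]
Let $h_r$ be the image of $\chi_r$ under
\[
H^1_{\et}(\cD,\Z/p^r)\xrightarrow{\ \sigma\ }H^1(\cD,\omega_{\cD/R}/p^r)\xrightarrow{\ \Tr\ }R/p^r.
\]
The classes $\chi_r$ are compatible as $r$ varies, so the $h_r$ define an element $h\in\widehat R$.

\begin{lemma}\label{lemma:residue}
The image of $h$ in $\OO_F[[s]]$ has non-zero constant term.
\end{lemma}
\begin{proof}
The trace commutes with base change, so we may compute on $\cD_0$. Put $\omega:=\omega_{\cD_0/\OO}$. Multiplication by $\sigma$ maps \eqref{eq:node} to the reduction modulo $p^r$ of the exact sequence of $\OO$-flat sheaves
\[
0\longrightarrow\omega\longrightarrow\nu_\ast\nu^\ast\omega\longrightarrow q_\ast q^\ast\omega\longrightarrow0.
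\]
Hence the constant term of $h$ is $\Tr(\partial(q^\ast\sigma))$, where $\partial\colon q^\ast\omega\to H^1(\cD_0,\omega)$ is the boundary map.

On the generic fibre, $\nu^\ast\omega$ is the canonical bundle of a smooth connected curve twisted by two points, so it has no $H^1$. Thus $\partial\otimes E$ is a surjection between one-dimensional spaces, and $\Tr\circ\partial$ is injective. By Lemma \ref{lemma:family} \ref{sigma}, we have $q^\ast\sigma\neq0$.
\end{proof}

For $\zeta\in\mu_{p^r}(E')$, let $\cL_\zeta$ be the line bundle on $\cD_{V'}$ obtained from $\chi_r$ through the map $\Z/p^r\to\mathbb G_m$, $1\mapsto\zeta$. It does not depend on $r$, and $\cL_{\zeta\zeta'}\simeq\cL_\zeta\otimes\cL_{\zeta'}$. Restricting to the generic fibre and pushing forward along $g$, we obtain homomorphisms
\begin{align}\label{def:psi}
\psi_j\colon\mu_{p^\infty}(E')\longrightarrow\Pic(\cD_{K'})\longrightarrow\CH_0(X_{K'}),
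\end{align}
which are compatible with enlarging $E'$.

\begin{proposition}\label{prop:formula}
There are an integer $c_j\geq0$ and an element $u_j\in\widehat R$ such that
\[
p^{c_j}\Phi_{V'}(\psi_j(\zeta))=u_j\,ds\wedge\dlog\zeta
\]
for all $E'$ and all $\zeta\in\mu_{p^\infty}(E')$. The lowest non-zero homogeneous term of $u_j$ in $\OO_F[[s]]$ has degree $j-1$.
\end{proposition}
\begin{proof}
By \eqref{eq:substitution}, on the generic fibre $\cD_{K_0}$ we have
\[
g^\ast\theta=\lambda s_1^{j-1}ds\wedge\sigma\qquad\text{for some }\lambda\in\Z[1/p]\setminus\{0\}.
\]
Choose $c=c_j$ so large that $p^c\lambda\in\Z$ and that $p^cg^\ast\theta$ extends to a section $\eta$ of $\Omega^m_{\cD_{V_0}}$. We use the same letter for its pull-back to $\cD_{V'}$.

We first express $\Phi_{V'}(\psi_j(\zeta))$ as an integral over $\cD_{V'}$. The special fibre of $\cD_{V_0}$ is geometrically reduced. By the valuative criterion, $g$ extends to a morphism $\cD^\circ\to\cX$ on an open subset $\cD^\circ\subset\cD_{V_0}$ which is smooth over $V_0$ and omits only finitely many points of the special fibre. As $\Omega^m_{\cD^\circ}$ is locally free, the equality $\eta=p^cg^\ast\theta$ holds on all of $\cD^\circ$.

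Write $\cL_\zeta$ as a difference of two very ample line bundles. By Bertini's theorem over the infinite residue field of $V'$, we get $\cL_\zeta\simeq\OO_{\cD_{V'}}(Y_1-Y_2)$, where $Y_1$ and $Y_2$ are finite \'etale over $V'$ and contained in $\cD^\circ_{V'}$. In particular, $Y_1$ and $Y_2$ are normal. Proposition \ref{prop:invariant} and Lemma \ref{lemma:divisors} \ref{horizontal} now give
\begin{align}\label{eq:integral}
p^c\Phi_{V'}(\psi_j(\zeta))=p\int_{Y_1}\eta-p\int_{Y_2}\eta=\varepsilon p\int_{\cD_{V'}}\eta\wedge c_1(\cL_\zeta).
\end{align}

It remains to evaluate the last integral. Apply \eqref{def:gamma} over $V_0$, with $m-1$ in place of $m$. The image of $\eta$ is $p^c\lambda s_1^{j-1}ds\otimes\sigma$, because this holds on the generic fibre and $\Omega^{m-1}_{V_0}$ is free. Using the same embedding and equations over $V'$, we find
\[
\gamma_{\cD_{V'}}(\eta\wedge\dlog\zeta)=\pm p^c\lambda s_1^{j-1}(ds\wedge\dlog\zeta)\otimes\sigma,
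\]
with a sign independent of $E'$ and $\zeta$. Coherent cohomology may be computed in the \'etale topology, where $c_1(\cL_\zeta)$ is the image of $\chi_r$ under $\Z/p^r\to\Omega^1_{\cD_{V'}}$, $1\mapsto\dlog\zeta$. Thus $\gamma_{\cD_{V'}}(\eta\wedge c_1(\cL_\zeta))$ is the image of $\chi_r$ under
\[
\Z/p^r\xrightarrow{\ \sigma\ }\omega_{\cD_{V'}/V'}/p^r\xrightarrow{\ \pm p^c\lambda s_1^{j-1}ds\wedge\dlog\zeta\ }\Omega^m_{V'}\otimes\omega_{\cD_{V'}/V'}.
\]
Taking traces, we see that \eqref{eq:integral} equals $u_j\,ds\wedge\dlog\zeta$ with $u_j=\pm p^{c+1}\lambda s_1^{j-1}h$. The last assertion follows from Lemma \ref{lemma:residue}.
\end{proof}

\subsection{Proofs of the theorems}
We shall use the following standard fact. Let $k_0$ be algebraically closed, let $K_1$ and $K_2$ be extensions of $k_0$, and let $K_{12}:=\Frac(K_1\otimes_{k_0}K_2)$. For any $k_0$-variety $U$, the map
\begin{align}\label{eq:injective}
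\CH_0(U_{K_1})\longrightarrow\CH_0(U_{K_{12}})
\end{align}
is injective. Indeed, $K_{12}$ is a union of function fields of smooth $K_1$-varieties with a rational point, and specialisation at such a point gives a left inverse at each stage.

\begin{corollary}[=Theorem \ref{thm:main}]\label{cor:main}
Let $K:=\Frac(K_\infty\otimes_{k_0}k)$, with $K_\infty$ as in \eqref{def:K}. Then $T(X_K)$ contains a subgroup isomorphic to $\bigoplus_\N\Q_p/\Z_p$ whose image in $\CH_0((X\setminus Z)_K)$ has infinite corank.
\end{corollary}
\begin{proof}
By \eqref{eq:injective}, it suffices to prove the statement for $K_\infty$. Put $\mu:=\mu_{p^\infty}(k_0)$. In the limit, \eqref{def:psi} gives homomorphisms $\psi_j\colon\mu\to\CH_0(X_{K_\infty})_{\tors}$.

The torsion points of $\Alb_X$ are defined over $k_0$. By Roitman's theorem, there is a unique homomorphism $\psi_j^0\colon\mu\to\CH_0(X_{k_0})_{\tors}$ with the same Albanese image as $\psi_j$. Thus $\psi_j-\psi_j^0$ takes values in $T(X_{K_\infty})$. We claim that, for every $J\geq1$, the map
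\[
\sum_{j=1}^J(\psi_j-\psi^0_j)\colon\mu^J\longrightarrow\CH_0((X\setminus Z)_{K_\infty})
\]
has finite kernel.

Suppose not. Then there is a non-zero vector $(a_j)\in\Z_p^J$ such that $(\zeta^{a_1},\dots,\zeta^{a_J})$ lies in the kernel for all $\zeta\in\mu$. Let $b$ be as in Lemma \ref{lemma:support}, let $c:=\max_{j\leq J}c_j$ and put
\[
u:=\sum_{j=1}^Jp^{b+c-c_j}a_ju_j\in\widehat R.
\]
The lowest terms of the $u_j$ have distinct degrees, so $u\neq0$. Choose $\zeta$ for this $u$ as in Lemma \ref{lemma:fontaine}.

For $E'$ large enough, the class $z:=\sum_j\psi_j(\zeta^{a_j})\in\CH_0(X_{K'})$ is the sum of a cycle supported on $Z_{K'}$ and a linear combination of points of $X(E')$. The map $\Phi_{V'}$ kills these points, since $\Omega^m_{\OO'}=0$. Hence $p^b\Phi_{V'}(z)=0$ by Lemma \ref{lemma:support}. On the other hand, Proposition \ref{prop:formula} gives
\[
p^{b+c}\Phi_{V'}(z)=u\,ds\wedge\dlog\zeta\neq0.
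\]
This contradiction proves the claim.

The images of all the maps $\psi_j-\psi_j^0$ generate a countable divisible $p$-primary subgroup of $T(X_{K_\infty})$. By the claim, this subgroup and its image in $\CH_0((X\setminus Z)_{K_\infty})$ have corank at least $J$ for every $J$. This finishes the proof.
\end{proof}

\begin{corollary}\label{cor:finite-groups}
Let $X$ be as in Theorem \ref{thm:main} and let $A$ be a finite abelian group. Then $A$ embeds in $T(X_K)$ for some finitely generated extension $K/k$. If $A$ is a $p$-group, then $K$ can be chosen of transcendence degree $m-1$.
\end{corollary}
\begin{proof}
A finite $p$-group embeds in the Albanese kernel over the field of Corollary \ref{cor:main}, and the embedding descends to a finitely generated subfield. In general, take such a field for each primary component of $A$ and form the fraction field of their tensor product over $k$. We conclude by \eqref{eq:injective}.
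\end{proof}

\begin{corollary}[=Theorem \ref{thm:surfaces}]
Let $X$ be a smooth projective surface over an algebraically closed field $k$ of characteristic zero. The following are equivalent:
\begin{enumerate}[label=$(\roman*)$]
\item\label{s1} $p_g(X)=0$.
\item\label{s2} Some integer $N\geq1$ kills $T(X_K)_{\tors}$ for all extensions $K/k$.
\item\label{s3} There is a prime $p$ such that the $p$-primary torsion of $T(X_K)$ has finite corank for all $K/k$ of transcendence degree one.
\end{enumerate}
\end{corollary}
\begin{proof}
Clearly \ref{s2} implies \ref{s3}, and \ref{s3} implies \ref{s1} by Theorem \ref{thm:main}.

Assume \ref{s1}. Replacing $k$ by a countable algebraically closed field of definition, we may use Hodge theory. Let $C$ be the normalisation of a curve in $X$ which contains a smooth ample curve and whose components span $\NS(X)_\Q$. The Gysin map $H^{i-2}(C,\Q)\to H^i(X,\Q)$ is surjective for $i\geq2$. By semisimplicity and the Lefschetz $(1,1)$-theorem, each K\"unneth component of the diagonal comes from a $\Q$-divisor on $C\times X$ or on $X\times C$. Hence, for some $N\geq1$,
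\[
N\Delta_X=\Gamma+\Gamma_1+\Gamma_2\in\CH^2(X\times X),
\]
where $\Gamma_1$ comes from $C\times X$, $\Gamma_2$ comes from $X\times C$, and $\Gamma$ has trivial integral cohomology class.

Let $z\in T(X_K)$ be killed by $n\geq1$. The action of $\Gamma_1$ on $\CH^2(X_K)$ factors through $\CH^2(C_K)=0$. That of $\Gamma_2$ factors through $\Pic(C_K)$, which injects into $\Pic(C_{\overline K})$, so it kills $z$ by \eqref{eq:kernel}. Finally, $z$ is the Bockstein of a class in the motivic cohomology group $H^3_M(X_K,\Z/n(2))$. By the Merkurjev--Suslin theorem \cite[\S18]{MS}, this group injects into $H^3_{\et}(X_K,\mu_n^{\otimes2})$. The correspondence $\Gamma$ acts on the latter through its \'etale cycle class, which is zero already over $k$. Thus $\Gamma_\ast z=0$, and so $Nz=0$.
\end{proof}

\end{document}
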